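\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{eg}[thm]{Example}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\bd}{\mathbf d}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\avg}{avg}

\title{\bf Second Order Master Equations and Sharp Convergence Rates for Monotone Mean Field Games with Rough Data}
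\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Lasry-Lions monotone mean field games with common noise on an arbitrary time horizon. The master equation is shown to have a unique weak solution when the data are Lipschitz in the state and continuous in the measure. If the data are Lipschitz in both variables, so is the solution. This removes the assumptions of Mou and Zhang on the gradients of the data and on the strict convexity of the Hamiltonian.

Our main result concerns the $N$-player game. If the data are $\gamma$-H\"older in the measure, under $\cW_1$ or under total variation, then every closed loop equilibrium with bounded controls is within $CN^{-\gamma/2}$ of the mean field equilibrium. The exponent does not depend on the dimension and is optimal in this class for every $\gamma\in(0,1]$. The proof extracts from the equilibrium, by rejection sampling, an exactly independent family of particles. For Lipschitz data we also prove gradient estimates of order $1/N$ for the Nash system, which give the rate $N^{-1/2}$ for Hamiltonians of arbitrary growth.
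\end{abstract}

\noindent{\bf Keywords.} Mean field game, master equation, Nash system, closed loop equilibria, propagation of chaos, rejection sampling

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 49N80, 35Q89, 91A16, 60H30

\section{Introduction}

\subsection{Literature review}
The value of a mean field game \cite{HMC,LL} with common noise of intensity $\beta\ge0$ formally solves the master equation
\begin{equation}\label{master}
\pa_tV+\tfrac{1+\beta^2}{2}\Delta_xV+H(x,\pa_xV)+F(x,\mu)+\mathcal MV=0,\qquad V(T,x,\mu)=G(x,\mu),
\end{equation}
where, for independent $\tilde\xi,\bar\xi$ with law $\mu$,
\begin{align*}
\mathcal MV:=\E\Big[&\pa_\mu V(t,x,\mu,\tilde\xi)\cdot\pa_pH\big(\tilde\xi,\pa_xV(t,\tilde\xi,\mu)\big)+\tfrac{\beta^2}{2}\operatorname{tr}\pa_{\mu\mu}V(t,x,\mu,\bar\xi,\tilde\xi)\\
&+\operatorname{tr}\big(\tfrac{1+\beta^2}2\pa_{\tilde x}\pa_\mu V+\beta^2\pa_x\pa_\mu V\big)(t,x,\mu,\tilde\xi)\Big].
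\end{align*}
For smooth monotone data, global classical solutions were constructed by Cardaliaguet-Delarue-Lasry-Lions \cite{CDLL} and Carmona-Delarue \cite{CD2}. Mou-Zhang \cite{MZ} proved global wellposedness with no differentiability in $\mu$. They assume that $F,G,\pa_xF,\pa_xG$ are all Lipschitz in $(x,\mu)$ and that $H$ is locally uniformly convex, and they raise the question of weakening the condition on the gradients \cite[Remark 2.7]{MZ}. That condition is still present in the recent extension by Li-Liu-Mou-Wu \cite{LLMW}. Other notions of nonsmooth solution appear in \cite{Bertucci,BLL,CS}. For continuous data, existence and uniqueness of equilibria are known in closely related settings from Carmona-Delarue-Lacker \cite{CDL} and Lacker-Le Flem \cite{LLF}.

There are two kinds of results on the convergence of closed loop $N$-player equilibria. The compactness method of Lacker \cite{Lacker}, extended in \cite{LLF,Djete}, covers continuous data and path dependent approximate equilibria, but gives no rate. The quantitative methods need more regularity. The works \cite{CDLL,CD2,DLR} use a classical solution of \eqref{master}; see also \cite{AL} for sharp propagation of chaos in a smooth setting. Cirant-Redaelli \cite{CR}, Cirant-Jackson-Redaelli \cite{CJR} and Jackson-M\'esz\'aros \cite{JM} estimate the Nash system directly, using derivatives of the data of order two or higher. Possama\"\i-Tangpi \cite{PT} use backward SDEs under Lipschitz and structural conditions. Under the assumptions of \cite{MZ}, the known rate for the trajectories is $N^{-1/\max(d,2+\varepsilon)}$. It requires a globally Lipschitz $H$, and the quadratic case is left open in \cite[Section 8]{MZ}.

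\subsection{The main results and contributions}
We first prove that \eqref{master} is wellposed when $F,G$ are monotone, Lipschitz in $x$ and continuous in $\mu$, and $H$ is convex. If $F,G$ are Lipschitz in $(x,\mu)$, then so is $V$. The individual noise supplies the missing regularity of the gradients, with the integrable constant $C/\sqrt{T-t}$.

Our main contribution is a convergence rate. Let $F,G$ be $\gamma$-H\"older in $\mu$ for the sum of the $\cW_1$ and total variation distances. When $\pa_pH$ is bounded and Lipschitz, they may even be discontinuous in $x$. We show that every path dependent $\varepsilon$-equilibrium $(\alpha^1,\dots,\alpha^N)$ with controls bounded by $R$ satisfies
\begin{equation}\label{introrate}
\frac1N\sum_{i=1}^N\E\int_0^T|\alpha^i_t-\alpha^{*,i}_t|^2dt\le C_R\big(\varepsilon+N^{-\gamma}\big),
\end{equation}
where $\alpha^{*,i}$ is the mean field strategy of player $i$. The exponent is optimal for each $\gamma\in(0,1]$. For Lipschitz data the trajectories therefore converge at the rate $N^{-1/2}$, which is the scale of the central limit theorem \cite{DLR} for smooth data. This holds although the values may converge no faster than $N^{-1/d}$. We are not aware of an earlier rate for $\gamma<1$, or for data continuous only in total variation.

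The proof starts from an idea of Lacker \cite{Lacker}: the Girsanov densities $\zeta^i$ of unilateral deviations are orthogonal martingales. We retain player $i$ with probability proportional to $\zeta^i$, and observe that the retained particles are exactly independent given the common noise. A reduction of multiplicative systems to independent ones, in a similar spirit, is used by Karagulyan \cite{Kar} for scalar inequalities. Monotonicity then allows us to evaluate the data at this independent sample instead of at the equilibrium.

Finally, for Lipschitz data and $H$ of any growth, we prove the estimates $|\pa_{x_i}v^i|\le C$ and $|\pa_{x_j}v^i|\le C/N$, $j\ne i$, for the Nash system. The equilibrium controls are then bounded, and \eqref{introrate} applies. The continuation scheme, and the use of the Lasry-Lions computation at the $N$-player level, follow \cite{CR}. To do without higher derivatives we apply monotonicity at the intermediate scale $N^{-3/4}$, and use the noise below that scale.

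Section \ref{s2} contains the setting. Section \ref{s3} treats the mean field equilibrium and Section \ref{s4} the master equation. Section \ref{s5} proves \eqref{introrate} and Section \ref{s6} the estimates for the Nash system. One standard proof and the examples showing optimality are in the Appendix.

\subsection{Some notations}
\begin{itemize}
\item $\cP_p$ is the set of probability measures on $\R^d$ with $\|\mu\|_p^p:=\int|x|^pd\mu<\infty$, equipped with $\cW_p$, and $\Theta:=[0,T]\times\R^d\times\cP_2$.
\item ${\rm TV}(\mu,\nu):=\sup_A|\mu(A)-\nu(A)|$ and $\bd:={\rm TV}+\cW_1$.
\item $\la\varphi,\mu\ra:=\int\varphi\,d\mu$, $\ \Phi(\mu):=\Phi(\cdot,\mu)$, and $\avg_i:=\frac1N\sum_{i=1}^N$.
\item $D_R:=\{(x,z)\in\R^{2d}:|z|\le R\}$, and $P_t$ is the semigroup generated by $\frac12\Delta$ on $\R^d$.
\item $I_R:\R^d\to\R^d$ is smooth and compactly supported, with $|I_R(z)|\le|z|$ and $I_R(z)=z$ for $|z|\le R$. We put $H_R(x,z):=H(x,I_R(z))$.
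\item $C,c>0$ depend only on $d,T,\beta,H$ and the constant $L_0$ below. Subscripts show any further dependence.
\end{itemize}

\section{Preliminaries and the main results}\label{s2}
We keep the signs of \cite{MZ}, so players maximize. The Lagrangian is $L(x,a):=\sup_z[a\cdot z-H(x,z)]\in(-\infty,\infty]$.

\subsection{The master equation}
Fix $t_0<T$ and $\mu\in\cP_2$. Under $\PP$, let $\xi\sim\mu$, $W$ and $B^0$ be independent, where $W,B^0$ are Brownian motions vanishing at $t_0$. They generate the filtration $(\cF_t)$, and $B^0$ generates $(\cF^0_t)$. Put $X:=\xi+W+\beta B^0$.

A {\it control} is a bounded progressively measurable process $\alpha$. Let $M^\alpha$ be the stochastic exponential of $\int\alpha\cdot dW$, and $d\PP^\alpha:=M^\alpha_Td\PP$. Under $\PP^\alpha$ the law of $B^0$ is unchanged, and $W-\int\alpha\,dt$ is a Brownian motion, also in the filtration $(\cF_t\vee\cF^0_T)$. Let $\rho^\alpha_t$ be the $\PP^\alpha$-law of $X_t$ given $\cF^0_T$. It is $\cF^0_t$-measurable.

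An {\it environment} is an $(\cF_t^0)$-progressively measurable flow $\rho$ with $\sup_t\E\|\rho_t\|_2^2<\infty$. Set
\[
J(\rho;\alpha):=\E^\alpha\Big[G(X_T,\rho_T)+\int_{t_0}^T\big(F(X_t,\rho_t)-L(X_t,\alpha_t)\big)dt\Big].
\]
A control $\alpha^*$ is a {\it mean field equilibrium} (MFE) at $(t_0,\mu)$ if it maximizes $J(\rho^{\alpha^*};\cdot)$. The associated system is
\begin{equation}\label{MFG}
\begin{aligned}
d\rho&=\big[\tfrac{1+\beta^2}2\Delta\rho-{\rm div}\big(\rho\,\pa_pH(x,\pa_xu)\big)\big]dt-\beta\pa_x\rho\cdot dB^0_t,&\rho_{t_0}&=\mu,\\
du&=-\big[\tfrac{1+\beta^2}2\Delta u+\beta\,{\rm div}\,v+H(x,\pa_xu)+F(x,\rho_t)\big]dt+v\cdot dB^0_t,&u_T&=G(\rho_T).
\end{aligned}
\end{equation}
It is understood in the sense of distributions in $x$, with $\pa_xu$ bounded and $\sup_t\E|u(t,0)|^2<\infty$. We use it in the usual equivalent form obtained from the shift $x=y+\beta B^0_t$. The first equation becomes a pathwise Fokker-Planck equation with bounded drift. It says that $\rho=\rho^\alpha$ for $\alpha_t=\pa_pH(X_t,\pa_xu(t,X_t))$. The second says that $\tilde u_t(y):=u(t,y+\beta B^0_t)$ satisfies
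\begin{equation}\label{mild}
\tilde u_t=\E_{\cF^0_t}\Big[P_{T-t}\tilde g+\int_t^TP_{s-t}\big(\tilde f_s+H(\cdot+\beta B^0_s,\nabla\tilde u_s)\big)ds\Big],
\end{equation}
where $\tilde g:=G(\cdot+\beta B^0_T,\rho_T)$ and $\tilde f_s:=F(\cdot+\beta B^0_s,\rho_s)$. The field $v$ is then given by martingale representation.

\begin{defn}\label{weak}
Let $V\in C^0(\Theta)$ have linear growth and be uniformly Lipschitz in $x$, with $\pa_xV(t,\cdot,\cdot)$ continuous for $t<T$. We call $V$ a weak solution of \eqref{master} if $V(T,\cdot,\cdot)=G$ and, for every $(t_0,\mu)$, there is an environment $\rho$ which solves \eqref{MFG} together with $u(t,x):=V(t,x,\rho_t)$.
\end{defn}

In \cite[Definition 6.1]{MZ}, $V$ is also Lipschitz in $\mu$, and the backward equation must hold along every solution of the forward one. We obtain both properties when the data are Lipschitz.

\subsection{The Nash system}
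Let $t_0=0$ and $N\ge2$. Under $\PP$, take independent $\xi_i\sim\mu_i\in\cP_2$ and Brownian motions $W^1,\dots,W^N,B^0$. Put
\[
X^i:=\xi_i+W^i+\beta B^0,\qquad m_t:=\avg_i\delta_{X^i_t},\qquad\mu:=\avg_i\mu_i.
\]
This covers both i.i.d.\ and deterministic initial states. A control is now a bounded process, progressively measurable for the filtration $(\cF_t)$ generated by all these variables. For a profile $\alpha=(\alpha^1,\dots,\alpha^N)$, the density of $\PP^\alpha$ is the stochastic exponential of $\sum_i\int\alpha^i\cdot dW^i$, and
\[
J_i(\alpha):=\E^\alpha\Big[G(X^i_T,m_T)+\int_0^T\big(F(X^i_t,m_t)-L(X^i_t,\alpha^i_t)\big)dt\Big].
\]
We call $\alpha$ an {\it $\varepsilon$-equilibrium} if each $J_i(\alpha)$ is finite and $\avg_i[\sup_aJ_i(\alpha^{-i},a)-J_i(\alpha)]\le\varepsilon$. In the {\it leave-one-out game}, which is the one considered in \cite{CDLL,MZ}, $m_t$ is replaced in $J_i$ by $m^{-i}_t:=\frac1{N-1}\sum_{j\ne i}\delta_{X^j_t}$.

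Write $\pa_j:=\pa_{x_j}$ and $\mathcal A:=\frac12\sum_j\Delta_{x_j}+\frac{\beta^2}2\sum_{j,k}\operatorname{tr}\pa_j\pa_k$. The Nash system on $[0,T]\times\R^{Nd}$ is
\begin{equation}\label{Nash}
\pa_tv^i+\mathcal Av^i+H(x_i,\pa_iv^i)+\sum_{k\ne i}b^k\cdot\pa_kv^i+f^i=0,\qquad v^i(T)=g^i.
\end{equation}
Here $b^k:=\pa_pH(x_k,\pa_kv^k)$, $f^i(\vec x):=F(x_i,m_{\vec x})$, $g^i(\vec x):=G(x_i,m_{\vec x})$ and $m_{\vec x}:=\avg_j\delta_{x_j}$, with the obvious change in the leave-one-out game. By It\^o's formula, a classical solution with bounded gradient gives the $0$-equilibrium $\alpha^i_t=b^i(t,\vec X_t)$, whose values are the $v^i$.

\begin{prop}[{\cite[Proposition 8.2]{MZ}}]\label{fixedN}
Let $F,G$ be Lipschitz in $(x,\mu)$ under $\cW_1$, and let $\pa_xH,\pa_pH$ be bounded and Lipschitz. Then \eqref{Nash} has a unique solution in $C^{1,2}([0,T)\times\R^{Nd})\cap C^0([0,T]\times\R^{Nd})$ with bounded gradient, and $|\nabla^2v^i|\le C_N/\sqrt{T-t}$.
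\end{prop}

This is stated in \cite{MZ} for the leave-one-out game. The other case follows by applying it to the data $\Phi(x,\frac1N\delta_x+\frac{N-1}N\mu)$, $\Phi=F,G$.

\subsection{Technical conditions and the main results}
The next three assumptions are in force throughout.

\begin{assum}\label{A1}
Each $\Phi\in\{F,G\}$ is Borel on $\R^d\times\cP_1$, $\Phi(x,\cdot)$ is $\bd$-continuous, and
\begin{gather}
|\Phi(0,\mu)|\le L_0(1+\|\mu\|_1),\qquad|\Phi(x,\mu)-\Phi(y,\mu)|\le L_0(1+|x-y|),\label{coarse}\\
\la\Phi(\mu)-\Phi(\nu),\mu-\nu\ra\le0.\label{mon}
\end{gather}
\end{assum}

\begin{assum}\label{A2}
$H\in C^1$ is convex in $z$, and $|\pa_xH(x,z)|\le L_0(1+|z|)$. On each $D_R$, the functions $\pa_xH,\pa_pH$ are bounded and Lipschitz.
\end{assum}

\begin{assum}\label{A3}
At least one of the following holds:

(a) $F$ and $G$ are $L_0$-Lipschitz in $x$;

(b) $\pa_pH$ is bounded and Lipschitz on $\R^{2d}$.
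\end{assum}

We say that the data are {\it Lipschitz} if (a) holds and $F,G$ are $L_0$-Lipschitz in $\mu$ under $\cW_1$. This condition and the three assumptions all follow from the hypotheses of \cite{MZ}. Our results are as follows.
\begin{itemize}
\item The master equation is wellposed for continuous data, and its solution is Lipschitz for Lipschitz data. See Theorem \ref{thm-master}.
\item Closed loop equilibria converge at a rate determined by the modulus of continuity of the data in $\mu$. See Theorem \ref{thm-rate} and Corollary \ref{chaos}, and Examples \ref{eg1} and \ref{eg2} for optimality.
\item For Lipschitz data, the Nash system satisfies gradient estimates uniform in $N$. See Theorem \ref{thm-Nash}.
\end{itemize}

\section{Some estimates for the mean field equilibrium}\label{s3}
We shall often use a singular Gronwall inequality. Let
\[
k(t,s):=\frac1{\sqrt{s-t}}+\frac1{\sqrt{T-s}}\ \ge\ \frac{\sqrt{T-t}}{\sqrt{s-t}\,\sqrt{T-s}}.
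\]
For bounded $q\ge0$ on $[t_0,T)$,
\begin{equation}\label{Gr}
q(t)\le a+A\int_t^Tk(t,s)q(s)ds\ \text{ for all }t\quad\Longrightarrow\quad q\le C_Aa.
\end{equation}
Indeed, H\"older's inequality with exponents $\frac32$ and $3$ reduces this to the usual Gronwall inequality for $q^3$.

\begin{lem}\label{smooth}
Let $\|\varphi\|_*:=\sup_y|\varphi(y)|/(1+|y-y_0|)^l$, where $l\in\{0,1,2\}$. In some filtration, let
\[
w_t=\E_t\Big[P_{T-t}g+\int_t^TP_{s-t}h_sds\Big],\qquad|h_s|\le R|\nabla w_s|+|f_s|,
\]
with $\nabla w$ bounded. If $\E\|g\|_*\le a$ and $\E\|f_s\|_*\le a/\sqrt{T-s}$, then
\[
\E\|w_t\|_*+\sqrt{T-t}\,\E\|\nabla w_t\|_*\le C_Ra.
\]
\end{lem}
\begin{proof}
We have $\|P_s\varphi\|_*+\sqrt s\|\nabla P_s\varphi\|_*\le C\|\varphi\|_*$. Thus $q(t):=\sqrt{T-t}\,\E\|\nabla w_t\|_*$ satisfies $q(t)\le Ca+C_R\int_t^Tk(t,s)(a+q(s))ds$. Apply \eqref{Gr}, and insert the result into the formula for $w$.
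\end{proof}

The loss from using the action $a$ when the gradient is $z$ is
\[
\Gamma(x,z,a):=L(x,a)+H(x,z)-a\cdot z.
\]
It is convex in $a$ and vanishes at $a=\pa_pH(x,z)$. Moreover,
\begin{equation}\label{coercive}
\Gamma(x,z,a)\ge c_R|a-\pa_pH(x,z)|^2\qquad\text{for }|a|,|z|\le R,
\end{equation}
and in case (b) no bound on $z$ is needed. To see this, let $A$ be the Lipschitz constant of $\pa_pH$ on $D_{R+1}$, or on $\R^{2d}$ in case (b). Testing the definition of $L$ at $z+h$ gives $\Gamma\ge(a-\pa_pH(x,z))\cdot h-\frac A2|h|^2$ for $|h|\le1$. Now take for $h$ a small multiple of $a-\pa_pH(x,z)$. No strict convexity of $H$ is used.

The following result on the control problem in a fixed environment is standard. It is proved in the Appendix.

\begin{prop}\label{best}
Let $\rho$ be an environment.

(i) The backward SDE
\[
Y_t=G(X_T,\rho_T)+\int_t^T[F(X_s,\rho_s)+H(X_s,Z_s)]ds-\int_t^TZ_s\cdot dW_s-\int_t^TZ^0_s\cdot dB^0_s
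\]
has a square integrable solution, with $|Z|\le C$ in case (a). For every control $\alpha$,
\begin{equation}\label{regret}
J(\rho;\alpha)=\E Y_{t_0}-\E^\alpha\int_{t_0}^T\Gamma(X_t,Z_t,\alpha_t)dt.
\end{equation}
Hence $\pa_pH(X,Z)$ is the unique maximizer of $J(\rho;\cdot)$. It is bounded by a constant $R_0\ge\|\pa_pH(\cdot,0)\|_\infty$ independent of $t_0,\mu,\rho$.

(ii) In case (a), \eqref{mild} has a unique solution with bounded gradient. It satisfies $Y_t=u(t,X_t)$, $Z_t=\pa_xu(t,X_t)$ and $|\pa_xu|\le C$, and $\pa_xu(t,\cdot)$ is $C/\sqrt{T-t}$-Lipschitz.
\end{prop}

We construct the equilibrium from a variational inequality for its Girsanov density. Variational inequalities were used for mean field game PDE systems by Ferreira-Gomes \cite{FG}. We need the following form of the Browder-Minty theorem \cite[Theorem III.1.4]{KS}. If $\mathcal C$ is a nonempty, closed, bounded, convex subset of a Hilbert space and $\mathcal B$ is monotone and continuous on $\mathcal C$, then some $p\in\mathcal C$ satisfies $(\mathcal Bp,p'-p)\ge0$ for all $p'\in\mathcal C$.

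\begin{prop}\label{MFE}
There is a unique MFE at every $(t_0,\mu)$.
\end{prop}
\begin{proof}
Let $\mathcal K:=\{M^\alpha_T:|\alpha|\le R_0\}$, a bounded subset of $L^2(\PP)$. For $M=M^\alpha_T\in\mathcal K$ put
\[
\mathcal L(M):=\E\int_{t_0}^TM^\alpha_tL(X_t,\alpha_t)dt.
\]
Since $L\ge-H(\cdot,0)$, $\mathcal L$ is bounded below. For $0\le\lambda\le1$,
\begin{equation}\label{mix}
\lambda M^\alpha+(1-\lambda)M^{\alpha'}=M^\kappa,\qquad\text{where}\quad\kappa:=\frac{\lambda M^\alpha\alpha+(1-\lambda)M^{\alpha'}\alpha'}{\lambda M^\alpha+(1-\lambda)M^{\alpha'}}.
\end{equation}
So $\mathcal K$ and $\mathcal L$ are convex. Suppose $M^{\alpha_n}_T$ converges in $L^2$. By the It\^o isometry, $M^{\alpha_n}$ and $M^{\alpha_n}\alpha_n$ converge in $L^2(dt\times d\PP)$. The limits satisfy $dM=U\cdot dW$ and $|U|\le R_0M$, so $M=M^\alpha>0$ for some $|\alpha|\le R_0$, and $\alpha_n\to\alpha$ a.e.\ along a subsequence. Thus $\mathcal K$ is closed. Fatou's lemma, applied to $L+H(\cdot,0)$, shows that $\mathcal L$ is lower semicontinuous.

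Next put
\[
A(M):=G(X_T,\rho^\alpha_T)-G(0,\rho^\alpha_T)+\int_{t_0}^T[F(X_t,\rho^\alpha_t)-F(0,\rho^\alpha_t)]dt.
\]
Then $|A(M)|\le C(1+\sup_t|X_t|)$, and $-A$ is monotone by \eqref{mon}. Since
\[
\E\,\bd(\rho^\alpha_t,\rho^{\alpha'}_t)\le\E\big[(1+|X_t|)|M^\alpha_T-M^{\alpha'}_T|\big],
\]
dominated convergence shows that $A:\mathcal K\to L^2$ is continuous. Up to a term independent of $\alpha'$, we have $J(\rho^\alpha;\alpha')=\E[A(M)M_T^{\alpha'}]-\mathcal L(M_T^{\alpha'})$. Comparison with the control $\pa_pH(X,0)$ therefore gives a number $r_0$ such that $\mathcal L\le r_0$ at the best response to $\rho^\alpha$, for all $M\in\mathcal K$.

Apply the Browder-Minty theorem to $\mathcal B(M,r):=(-A(M),1)$ on $\{(M,r)\in\mathcal K\times\R:\mathcal L(M)\le r\le r_0\}$. Let $(M,r)$ be the solution and $M'$ the density of the best response. Testing with $(M',\mathcal L(M'))$ gives $\E[A(M)M]-\mathcal L(M)\ge\E[A(M)M']-\mathcal L(M')$. So $M$ is the density of an MFE.

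If $\alpha,\alpha'$ are two MFEs with flows $\rho,\rho'$, then \eqref{mon} gives
\begin{equation}\label{LL}
[J(\rho;\alpha)-J(\rho;\alpha')]+[J(\rho';\alpha')-J(\rho';\alpha)]\le0.
\end{equation}
Both brackets are nonnegative. Hence $\alpha'$ maximizes $J(\rho;\cdot)$, and $\alpha'=\alpha$.
\end{proof}

In case (a), the last two propositions show that \eqref{MFG} has exactly one solution $(\rho,u)$. We write $b(t,x):=\pa_pH(x,\pa_xu(t,x))$ and define
\begin{equation}\label{V}
V(t_0,x,\mu):=u(t_0,x),\qquad V(T,\cdot,\cdot):=G.
\end{equation}

\begin{prop}\label{stab}
Assume (a). Let $(\rho,u)$ and $(\rho',u')$ start from $(t_0,\mu)$ and $(t_0,\mu')$. Put $\delta:=\cW_1(\mu,\mu')$ and $\varphi:=(u-u')(t_0,\cdot)$. Then $\la\varphi,\mu-\mu'\ra\le0$ and
\[
D^2:=\sup_t\E\,\cW_1^2(\rho_t,\rho'_t)\le C\delta^2+C\delta(T-t_0)\|\nabla\varphi\|_\infty.
\]
\end{prop}
\begin{proof}
The feedbacks $b,b'$ are $C/\sqrt{T-t}$-Lipschitz in $x$. We can thus realize the two equilibrium states $X,X'$ as strong solutions driven by the same noises, with $\E|\xi-\xi'|=\delta$. Let $I:=\E\int_{t_0}^T|b-b'|^2(t,X'_t)dt$. Use \eqref{regret} for each of the four terms in \eqref{LL}, which remains valid for different initial laws. By \eqref{coercive},
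\[
cI\le\la\varphi,\mu'-\mu\ra\le\delta\|\nabla\varphi\|_\infty.
\]
Gronwall's inequality gives $|X_t-X'_t|\le C|\xi-\xi'|+C\int_{t_0}^T|b-b'|(s,X'_s)ds$. Conditioning on $\cF^0_T$ and squaring, we get $D^2\le C\delta^2+C(T-t_0)I$.
\end{proof}

\section{The weak solution of the master equation}\label{s4}

\begin{thm}\label{thm-master}
Assume (a), and let $F,G$ be continuous in $\mu$ under $\cW_1$.

(i) The function $V$ in \eqref{V} is the unique weak solution of \eqref{master}, and each $V(t,\cdot,\cdot)$ satisfies \eqref{mon}.

(ii) If the data are Lipschitz, then $V$ and $\sqrt{T-t}\,\pa_xV$ are $C$-Lipschitz in $(x,\mu)$ under $\cW_1$. The forward equation in \eqref{MFG}, with $u=V(t,x,\rho_t)$, then has only one solution.
\end{thm}
\begin{proof}
(i) Linear growth and the Lipschitz bound in $x$ follow from Proposition \ref{best}. Monotonicity follows from Proposition \ref{stab}, which also gives $D^2\le C(\delta+\delta^2)$.

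For continuity, let $\mu,\mu'$ range over a bounded subset of $\cP_2$. For $\Phi=F,G$ put
\[
\chi_s:=\sup_y(1+|y|)^{-2}\big|\Phi(y+\beta B^0_s,\rho_s)-\Phi(y+\beta B^0_s,\rho'_s)\big|.
\]
These variables are bounded in $L^2$. The event $\{\|\rho_s\|_2+\|\rho'_s\|_2+|B^0_s|\le n\}$ has probability $1-O(n^{-2})$. On this event $\chi_s$ is bounded by a modulus of continuity, depending on $n$, evaluated at $\cW_1(\rho_s,\rho'_s)$. This is because $\Phi$ has linear growth and balls of $\cP_2$ are compact in $\cP_1$. Hence $\sup_s\E\chi_s\to0$ as $\delta\to0$, uniformly in $t_0$.

Apply Lemma \ref{smooth} with $l=2$ to $\tilde u-\tilde u'$. It shows that $V$ and $\sqrt{T-t}\,\pa_xV$ are uniformly $\cW_1$-continuous in $\mu$ on bounded sets, uniformly in $t$. Next, conditionally on $\cF^0_t$, the restriction of $(\rho,u)$ to $[t,T]$ solves \eqref{MFG} from $(t,\rho_t)$. By uniqueness,
\begin{equation}\label{flow}
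u(t,x)=V(t,x,\rho_t).
\end{equation}
With \eqref{mild} this gives $V(t_0,x,\mu)=\E V(t,x+W_t+\beta B^0_t,\rho_t)+O(t-t_0)$, uniformly on bounded sets. Since $\E\,\cW_2^2(\rho_t,\mu)\le C(t-t_0)$, $V$ is also continuous in time. By \eqref{flow} it is a weak solution. Any weak solution produces a solution of \eqref{MFG} from each $(t_0,\mu)$, and so equals $V$.

(ii) Lemma \ref{smooth} with $l=0$ gives $\|\varphi\|_\infty+\sqrt{T-t_0}\,\|\nabla\varphi\|_\infty\le CD$. By Proposition \ref{stab}, $D^2\le C\delta^2+C\delta D$, so $D\le C\delta$. Together with Proposition \ref{best} (ii), this proves the Lipschitz bounds. The forward equation is now a McKean-Vlasov equation whose drift has an integrable Lipschitz constant, so its solution is unique.
\end{proof}

\begin{rem}
By \cite[Theorem 6.2]{MZ}, under Assumptions 2.5 and 2.8 of that paper, a Lipschitz function with continuous $\pa_xV(t,\cdot,\cdot)$ is a weak solution if and only if it is a good solution. Thus the global wellposedness of both notions, \cite[Theorems 5.3 and 6.2]{MZ}, holds without their Assumption 2.6 (Lipschitz gradients) and Assumption 2.9 (uniform convexity). Their third notion requires $\pa_xG$ to be Lipschitz by definition.
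\end{rem}

\section{Convergence of closed loop equilibria}\label{s5}
Let $\omega:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with $\omega(0+)=0$ and $\omega(1)=1$. In this section we assume
\begin{equation}\label{omega}
|\Phi(x,\mu)-\Phi(x,\nu)|\le L_0\,\omega(\bd(\mu,\nu)),\qquad\Phi=F,G.
\end{equation}
By concavity, $\omega(r)\ge r$ on $[0,1]$ and
\begin{equation}\label{concave}
\omega(r)\le\omega(\delta)(1+r/\delta)\qquad\text{for all }r,\delta>0.
\end{equation}
Let $\alpha^*$ be the MFE at $(0,\mu)$, where $\mu=\avg_i\mu_i$. Let $\rho$ be its flow and $(Y,Z)$ the solution in Proposition \ref{best}. These are functionals of $(\xi,W,B^0)$. Since $\mu_i\ll\mu$, we may evaluate them at $(\xi_i,W^i,B^0)$, which defines $\alpha^{*,i},Y^i,Z^i$. Put
\[
\Lambda:=1+\|\mu\|_2^2,\qquad\eta_N:=\omega(N^{-1})+\omega(N^{-1/2})^2.
\]
For $\omega(r)=r^\gamma$ we have $\eta_N=2N^{-\gamma}$. We fix $R\ge R_0$. In this section the constants may depend on $R$, but not on $N$, $\omega$ or the $\mu_i$.

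\begin{thm}\label{thm-rate}
Assume \eqref{omega}. Let $\alpha$ be an $\varepsilon$-equilibrium of the $N$-player game, or of the leave-one-out game, with $|\alpha^i|\le R$ for all $i$. Then
\[
e:=\avg_i\E^\alpha\int_0^T|\alpha^i_t-\alpha^{*,i}_t|^2dt\le C(\varepsilon+\Lambda\eta_N).
\]
\end{thm}

We need an elementary estimate.

\begin{lem}\label{density}
Let $B$ be a Brownian motion, let $|a|\le2R$, and let $\zeta$ be the stochastic exponential of $\int a\cdot dB$. Then
\[
\E(\zeta_T-1)^2+\E\frac{(\zeta_T-1)^2}{\zeta_T}\le C\,\E\int_0^T|a_t|^2dt.
\]
\end{lem}
\begin{proof}
By It\^o's formula,
\[
\E(\zeta_t-1)^2=\E\int_0^t\zeta_s^2|a_s|^2ds,\qquad\E\frac{(\zeta_t-1)^2}{\zeta_t}=\E\zeta_t^{-1}-1=\E\int_0^t\zeta_s^{-1}|a_s|^2ds.
\]
Now use $\zeta^2\le2+2(\zeta-1)^2$, $\ \zeta^{-1}\le2+4(\zeta-1)^2/\zeta$, and Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rate}]
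We have $\bd(m_t,m^{-i}_t)\le(1+|X^i_t|+\|m^{-i}_t\|_1)/N$. By \eqref{concave}, passing from one game to the other changes the rewards of controls bounded by $R$ by at most $C\Lambda\omega(1/N)$, on average over $i$. Only such controls are used below, so it suffices to treat the game with $m_t$.

Write $\Q:=\PP^\alpha$, $\E:=\E^\Q$ and $B^i:=W^i-\int\alpha^idt$. Let $e_i$ be the $i$-th term in the average defining $e$. We proceed in five steps.

\medskip
{\it Step 1. The deviations.} Let $J^\rho_i$ be $J_i$ with $m$ replaced by $\rho$. The proof of \eqref{regret} gives, for every profile $a$,
\[
J^\rho_i(a)=\E Y^i_0-\E^a\int_0^T\Gamma(X^i_t,Z^i_t,a^i_t)dt.
\]
Put $r_i:=\E\int_0^T\Gamma(X^i_t,Z^i_t,\alpha^i_t)dt$. It is finite, and $r_i\ge ce_i$ by \eqref{coercive}.

Let $\bar\alpha^i$ be the $\Q$-optional projection of $\alpha^i$ on the filtration of $(\xi_i,W^i,B^0)$. By L\'evy's theorem, $(W^i-\int\bar\alpha^idt,B^0)$ is a Brownian motion in that filtration. By uniqueness in law for bounded drifts, the $\Q$-law of $(\xi_i,W^i,B^0)$ is therefore that of a single player using $\bar\alpha^i$.

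Let $\kappa^i=\kappa^i(t,\xi_i,W^i,B^0)$ be the mixture \eqref{mix} of $\bar\alpha^i$ and $\alpha^{*,i}$ with $\lambda=\frac12$. Testing at such an intermediate point is Minty's device. Let $\Q^i:=\PP^{(\alpha^{-i},\kappa^i)}$. Then $d\Q^i=\zeta^i_Td\Q$, where $\zeta^i$ is the stochastic exponential of $\int(\kappa^i-\alpha^i)\cdot dB^i$. We record three facts.

First, $\kappa^i$ is a convex combination of $\bar\alpha^i$ and $\alpha^{*,i}$, and $\bar\alpha^i$ is an orthogonal projection. Hence
\begin{equation}\label{kappa}
\E\int_0^T|\kappa^i_t-\alpha^i_t|^2dt\le2e_i.
\end{equation}
Second, let $\nu^i_t$ be the $\Q^i$-law of $X^i_t$ given $\cF^0_T$. Since $\kappa^i$ depends only on $(\xi_i,W^i,B^0)$, \eqref{mix} gives
\begin{equation}\label{mid}
\nu_t:=\avg_i\nu^i_t=\tfrac12(\bar m_t+\rho_t),\qquad\text{where}\quad\bar m_t:=\E[m_t|\cF^0_T].
\end{equation}
Third, by \eqref{mix}, the convexity of $\Gamma$ and Jensen's inequality,
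\[
\E^{\Q^i}\int_0^T\Gamma(X^i_t,Z^i_t,\kappa^i_t)dt\le\frac12\E\int_0^T\Gamma(X^i_t,Z^i_t,\bar\alpha^i_t)dt\le\frac{r_i}2.
\]
So the deviation increases $J_i^\rho$ by at least $r_i/2$. The equilibrium property now yields
\begin{equation}\label{nashineq}
\varepsilon\ge ce+\cT_G(T)+\int_0^T\cT_F(t)dt,
\end{equation}
where $\cT_\Phi(t):=\avg_i\E\big[(\zeta^i_T-1)\big(\Phi(X^i_t,m_t)-\Phi(X^i_t,\rho_t)\big)\big]$. We claim that, for every $K\ge2$,
\begin{equation}\label{claim}
\cT_\Phi(t)\ge-\frac{Ce}K-C_K\big(\Lambda\eta_N+\sqrt{e\Lambda\eta_N}\big),
\end{equation}
with $C$ independent of $K$. The theorem follows by taking $K$ large and using Young's inequality. From now on $\Phi$, $t$ and $K$ are fixed, and we drop $t$ from $X^i,m,\bar m,\rho,\nu^i,\nu$.

\medskip
{\it Step 2. An exactly independent sample.} Let $\tau_i:=\inf\{s:\zeta^i_s\ge K\}\wedge T$ and $\hat\zeta^i:=\zeta^i_{\tau_i}\le K$. By Lemma \ref{density}, \eqref{kappa} and Chebyshev's inequality,
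\begin{equation}\label{stop}
\E(\hat\zeta^i-1)^2+\E\frac{(\hat\zeta^i-1)^2}{\hat\zeta^i}\le Ce_i,\qquad\Q(\tau_i<T)\le\frac{Ce_i}{K^2}.
\end{equation}
After $\tau_i$ we continue particle $i$ with fresh noise. Add independent Brownian motions $U^1,\dots,U^N$ to the space, and put
\[
\hat W^i_s:=W^i_{s\wedge\tau_i}+U^i_s-U^i_{s\wedge\tau_i},\qquad\hat\kappa^i_s:=\kappa^i(s,\xi_i,\hat W^i,B^0),\qquad\hat X^i:=\xi_i+\hat W^i_t+\beta B^0_t.
\]
Multiply the measure by the stochastic exponential of $\sum_i\int\hat\kappa^i\cdot dU^i$. This does not change the law of the original variables, and we still write $\Q$ and $\E$.

Let $S\subset\{1,\dots,N\}$. The $B^i$ are independent Brownian motions, so $\prod_{i\in S}\hat\zeta^i$ is again a Girsanov density. Under the corresponding measure, $B^0$ and $\hat W^i-\int\hat\kappa^ids$, $i\in S$, are independent Brownian motions, independent of the initial states. By uniqueness in law, for bounded Borel functions $\varphi_i$,
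\begin{equation}\label{product}
\E\Big[\prod_{i\in S}\hat\zeta^i\varphi_i(\hat X^i)\,\Big|\,\cF^0_T\Big]=\prod_{i\in S}\la\varphi_i,\nu^i\ra.
\end{equation}

Let $\mathcal G$ be the $\sigma$-algebra generated by everything so far. Given $\mathcal G$, draw independent Bernoulli variables $\theta_i$ with means $\hat\zeta^i/K$. Put $\Xi_i:=\hat X^i$ if $\theta_i=1$, and $\Xi_i:=\dagger$, a cemetery point, otherwise. If the $\varphi_i$ vanish at $\dagger$, then \eqref{product} reads
\[
\E\Big[\prod_{i\in S}\varphi_i(\Xi_i)\,\Big|\,\cF^0_T\Big]=\prod_{i\in S}\frac{\la\varphi_i,\nu^i\ra}K.
\]
Every bounded function is a constant plus a function vanishing at $\dagger$. Therefore
\begin{equation}\label{indep}
\text{given $\cF^0_T$, the $\Xi_i$ are independent, with laws }\tfrac1K\nu^i+\big(1-\tfrac1K\big)\delta_\dagger.
\end{equation}
Let $n:=\sum_i\theta_i$, $w:=Kn/N$ and $\hat m:=\frac1n\sum_i\theta_i\delta_{\hat X^i}$, with $\hat m:=\delta_0$ if $n=0$. By \eqref{indep},
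\begin{equation}\label{w}
0\le w\le K,\qquad\E[w|\cF^0_T]=1,\qquad\E[w\hat m|\cF^0_T]=\nu,\qquad\|w-1\|_{L^4}\le C_KN^{-1/2}.
\end{equation}

\medskip
{\it Step 3. Estimates for the sample.} We center the data at their mean over the sample:
\[
\Psi(x,\lambda):=\Phi(x,\lambda)-\E[\Phi(x,\hat m)|\cF^0_T],\qquad\Psi_i(x):=\E\big[\Psi(x,\hat m)\,\big|\,\cF^0_T,(\Xi_j)_{j\ne i}\big].
\]
The function $\Psi$ still satisfies \eqref{mon} and \eqref{omega}, and $|\Psi(x,\lambda)-\Psi(y,\lambda)|\le2L_0(1+|x-y|)$.

Let $\hat m^{-i}$ and $n_i$ be defined like $\hat m$ and $n$, with $\theta_i$ replaced by $0$. Then
\[
d_i:=\bd(\hat m,\hat m^{-i})\le\theta_i\,\frac{1+|\hat X^i|+\|\hat m^{-i}\|_1}{1+n_i}.
\]
By \eqref{indep}, $n_i$ is binomial with parameters $N-1$ and $1/K$, so $\E(1+n_i)^{-2}\le2K^2/N^2$. Given $n_i$, the retained indices $j\ne i$ form a uniformly distributed subset. As $\E\|\nu^j\|_2^2\le C(1+\|\mu_j\|_2^2)$, we get $\E[\|\hat m^{-i}\|_1^2|n_i]\le C\Lambda$. Hence
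\begin{equation}\label{di}
\avg_i\E d_i^2\le C_K\Lambda N^{-2}.
\end{equation}
Comparing both $\Psi(x,\hat m)$ and $\Psi_i(x)$ with $\Psi(x,\hat m^{-i})$, and using \eqref{concave} with $\delta=1/N$, we obtain
\begin{equation}\label{loo}
\avg_i\E\sup_x|\Psi(x,\hat m)-\Psi_i(x)|\le2L_0\avg_i\E\,\omega(d_i)\le C_K\Lambda\eta_N.
\end{equation}

Now take $\delta=N^{-1/2}$ and $A:=L_0\omega(\delta)/\delta$. The function $\lambda\mapsto\inf_{\lambda'}[\Phi(x,\lambda')+A\,\bd(\lambda,\lambda')]$ is universally measurable and $A$-Lipschitz. By \eqref{concave} it is within $L_0\omega(\delta)$ of $\Phi(x,\cdot)$. We apply to it the Efron-Stein inequality \cite[Theorem 3.1]{BLM}: a function $Z$ of independent variables satisfies ${\rm Var}\,Z\le\sum_i\E(Z-Z_i)^2$ whenever $Z_i$ does not depend on the $i$-th variable. This gives, for all $x$,
\begin{equation}\label{var}
\E[\Psi(x,\hat m)^2|\cF^0_T]\le\sigma^2:=C\omega(\delta)^2\Big(1+N\sum_i\E[d_i^2|\cF^0_T]\Big),\qquad\E\sigma^2\le C_K\Lambda\eta_N,
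\end{equation}
where the last bound uses \eqref{di}.

Finally, given $\cF^0_T$, the random function $\Psi_i$ is centered and independent of $\Xi_i$. Also $\E[K\theta_i|\mathcal G,(\theta_j)_{j\ne i}]=\hat\zeta^i$. Thus
\begin{equation}\label{orth}
\E[\hat\zeta^i\Psi_i(\hat X^i)]=\E[K\theta_i\Psi_i(\hat X^i)]=0,\qquad\E[\hat\zeta^i\Psi_i(\hat X^i)^2]=\E[K\theta_i\Psi_i(\hat X^i)^2]\le\E\sigma^2.
\end{equation}

\medskip
{\it Step 4. Passing to the sample by monotonicity.} Write $\cT_\Phi(t)=\cT_1+\cT_2$, where
\[
\cT_1:=\avg_i\E[(\zeta^i_T-1)\Psi(X^i,m)],\qquad\cT_2:=-\avg_i\E[(\zeta^i_T-1)\Psi(X^i,\rho)].
\]
By \eqref{mid}, \eqref{w} and monotonicity,
\begin{equation}\label{T2}
\cT_2=\E\la\Psi(\rho),\bar m-\nu\ra=\E\la\Psi(\rho),\nu-\rho\ra=\E[w\la\Psi(\rho),\hat m-\rho\ra]\ge\E[w\la\Psi(\hat m),\hat m-\rho\ra].
\end{equation}

In $\cT_1$ we first replace $\zeta^i_T$ by $\hat\zeta^i$. The variable $\psi_i:=\Psi(X^i_{t\wedge\tau_i},m_{t\wedge\tau_i})$ is $\cF_{\tau_i}\vee\cF^0_T$-measurable, and $\zeta^i$ is a martingale in the filtration $(\cF_s\vee\cF^0_T)$. So $\E[(\zeta^i_T-\hat\zeta^i)\psi_i]=0$. Since $\omega(r)\le1+r$,
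\[
|\Psi(X^i,m)-\psi_i|\le C\Big(1+|X^i_t-X^i_{t\wedge\tau_i}|+\avg_j|X^j_t-X^j_{t\wedge\tau_i}|\Big).
\]
Given $\cF_{\tau_i}$, the right side has second moment at most $C$, and $\zeta^i_T-\hat\zeta^i$ has second moment at most $CK^2\mathbf 1_{\{\tau_i<T\}}$. By \eqref{stop},
\begin{equation}\label{err1}
\big|\E[(\zeta^i_T-\hat\zeta^i)\Psi(X^i,m)]\big|\le CK\,\Q(\tau_i<T)\le Ce_i/K.
\end{equation}
Next, $X^i-\hat X^i$ is a difference of increments over $[t\wedge\tau_i,t]$ of Brownian motions with bounded drifts. Hence
\begin{equation}\label{err2}
\E\sup_\lambda|\Psi(X^i,\lambda)-\Psi(\hat X^i,\lambda)|\le2L_0\,\E\big[\mathbf 1_{\{\tau_i<T\}}(1+|X^i-\hat X^i|)\big]\le Ce_i/K^2.
\end{equation}
Put $\bar\zeta:=\avg_i\hat\zeta^i=\E[w|\mathcal G]$. By \eqref{err1}, \eqref{err2} and $\hat\zeta^i\le K$, the term $\cT_1$ is within $Ce/K$ of
\[
\avg_i\E[\hat\zeta^i\Psi(\hat X^i,m)]-\E\la\Psi(m),m\ra=\E[w\la\Psi(m),\hat m-m\ra]+\E[(\bar\zeta-1)\la\Psi(m),m\ra].
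\]
The $\hat\zeta^i$ are uncorrelated by \eqref{product}, so $\E(\bar\zeta-1)^2\le Ce/N$. By \eqref{coarse}, $\E\la\Psi(m),m\ra^2\le C\Lambda$. By monotonicity, $\la\Psi(m),\hat m-m\ra\ge\la\Psi(\hat m),\hat m-m\ra$. Adding \eqref{T2}, we conclude that
\begin{equation}\label{reduced}
\cT_\Phi(t)\ge\E\big[w\la\Psi(\hat m),2\hat m-\rho-m\ra\big]-Ce/K-C\sqrt{e\Lambda/N}.
\end{equation}

\medskip
{\it Step 5. The three remaining terms.} Recall that $1/N\le\eta_N$. By \eqref{loo} and \eqref{orth},
\[
\big|\E[w\la\Psi(\hat m),\hat m\ra]\big|=\Big|\avg_i\E[K\theta_i\Psi(\hat X^i,\hat m)]\Big|\le C_K\Lambda\eta_N.
\]
Since $\rho$ is $\cF^0_T$-measurable, \eqref{w} and \eqref{var} give
\[
\big|\E[w\la\Psi(\hat m),\rho\ra]\big|=\big|\E[(w-1)\la\Psi(\hat m),\rho\ra]\big|\le C_K\Lambda\eta_N.
\]
For the last term, \eqref{err2}, \eqref{loo} and $w\le K$ show that $\E[w\la\Psi(\hat m),m\ra]$ is within $Ce/K+C_K\Lambda\eta_N$ of $\avg_i\E[w\Psi_i(\hat X^i)]$. By \eqref{orth} and the Cauchy-Schwarz inequality,
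\[
\big|\E[w\Psi_i(\hat X^i)]\big|^2=\big|\E[(w-\hat\zeta^i)\Psi_i(\hat X^i)]\big|^2\le\E\frac{(w-\hat\zeta^i)^2}{\hat\zeta^i}\;\E\sigma^2\le C_K\Big(e_i+\frac1N\Big)\Lambda\eta_N.
\]
The last inequality uses \eqref{stop}, \eqref{w} and $\|1/\hat\zeta^i\|_{L^2}\le C$. Inserting the three bounds into \eqref{reduced} proves \eqref{claim}.
\end{proof}

We now deduce propagation of chaos. In case (a), let $X^{*,i}$ solve, under $\PP^\alpha$,
\[
dX^{*,i}_t=b(t,X^{*,i}_t)dt+dB^i_t+\beta dB^0_t,\qquad X^{*,i}_0=\xi_i.
\]
These are conditionally independent mean field trajectories. Their sampling error is
\[
s_N:=\sup_t\big\|\cW_1\big(\textstyle\avg_i\delta_{X^{*,i}_t},\rho_t\big)\big\|_{L^2}.
\]

\begin{cor}\label{chaos}
In the setting of Theorem \ref{thm-rate}, the following hold.

(i) The relative entropy of $\PP^\alpha$ with respect to $\PP^{(\alpha^{*,1},\dots,\alpha^{*,N})}$ is at most $CN(\varepsilon+\Lambda\eta_N)$. It is at most $C\Lambda$ if $\varepsilon=0$ and $\omega(r)=r$.

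(ii) In case (a), $\ \avg_i\E^\alpha\sup_t|X^i_t-X^{*,i}_t|^2\le C(\varepsilon+\Lambda\eta_N)$.

(iii) If the data are Lipschitz, $\varepsilon=0$ and $\xi_j=x_j$ for all $j$, then for every $i$,
\[
|J_i(\alpha)-V(0,x_i,m_{\vec x})|+\sup_t\|\cW_1(m_t,\rho_t)\|_{L^2(\PP^\alpha)}\le C\big(s_N+\sqrt{\Lambda/N}\big).
\]
\end{cor}
\begin{proof}
The entropy in (i) equals $Ne/2$. Since $\alpha^{*,i}_t=b(t,X^i_t)$, Gronwall's inequality gives $\sup_t|X^i_t-X^{*,i}_t|\le C\int_0^T|\alpha^i_t-\alpha^{*,i}_t|dt$. This proves (ii) and the bound on $\cW_1(m_t,\rho_t)$ in (iii). The same bound holds for $m^{-i}_t$, because $|x_i|^2\le N\Lambda$.

The two values in (iii) are the suprema of $J_i(\alpha^{-i},a)$ and of $J^\rho_i(\alpha^{-i},a)$ over $|a|\le R$. The densities of these deviations are bounded in $L^2(\PP^\alpha)$, so the Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{rem}
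Unlike the trajectories, the values cannot have a dimension free rate. Take $\beta=0$, $T=1$, $F=0$, $H=\frac12|z|^2$, $\vec x=0$ and $G(x,\mu)=\cW_1(\mu,\mathcal N(0,I_d))$. Then $V(0,0,\delta_0)=0$. Every measure with $N$ atoms is at distance at least $cN^{-1/d}$ from $\mathcal N(0,I_d)$. Hence every equilibrium satisfies $J_i(\alpha)\ge J_i(\alpha^{-i},0)\ge cN^{-1/d}$.
\end{rem}

\section{Uniform estimates for the Nash system}\label{s6}
Under the assumptions of \cite[Section 8]{MZ}, $\pa_pH$ is bounded, so Section \ref{s5} applies at once to the solution of \eqref{Nash}, in both games. For general $H$ we need a bound on $\pa_iv^i$ that is uniform in $N$. Put $\pi_{ij}:=\mathbf 1_{\{i=j\}}+1/N$, so that $\sum_j\pi_{ij}=2$. Matrices carry the operator norm.

\begin{thm}\label{thm-Nash}
Let the data be Lipschitz. There is $N_0$ such that, for $N\ge N_0$, the system \eqref{Nash} has a unique classical solution with bounded gradient, and
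\[
|\pa_jv^i|+\sqrt{T-t}\,|\pa_i\pa_jv^i|\le C\pi_{ij}\qquad\text{for all }i,j.
\]
Consequently, Theorem \ref{thm-rate} and Corollary \ref{chaos} hold for its equilibrium, with $\varepsilon=0$ and $\eta_N=2/N$. The same is true in the leave-one-out game if $F,G$ are also $L_0$-Lipschitz under ${\rm TV}$.
\end{thm}
\begin{proof}
Uniqueness follows from Proposition \ref{fixedN} by truncating $H$. Let $K>4L_0$ and $A>2L_0$ be constants to be chosen. Let $v$ be the solution given by Proposition \ref{fixedN} for the Hamiltonian $H_{K+1}$. Consider the bounds
\begin{equation}\label{boot}
\sum_j|\pa_jv^i|\le K,\qquad\sqrt{T-t}\,|\pa_i\pa_jv^i|\le A\pi_{ij}\qquad\text{for all }i,j,\vec x.
\end{equation}
While they hold, the truncation is inactive.

The functions $f^i,g^i$ are $2L_0\pi_{ij}$-Lipschitz in $x_j$, and $|(\pa_t+\mathcal A)\nabla v^i|\le C_{N,K}/\sqrt{T-t}$. By Duhamel's formula, $\nabla v^i$ and $\nabla^2v^i$ are continuous in $t<T$, uniformly in $\vec x$, and
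\begin{equation}\label{terminal}
\max\big(|\pa_jv^i|,\ \sqrt{T-t}\,|\pa_i\pa_jv^i|\big)\le2L_0\pi_{ij}+C_{N,K}\sqrt{T-t}.
\end{equation}
So \eqref{boot} holds near $T$. By continuity, it suffices to assume \eqref{boot} on some $[t_*,T)$ and to prove it there with $K/2$ and $A/2$. Below, $N$ is large in terms of $K$ and $A$, and $C$ depends on neither.

\medskip
{\it Step 1. Linear estimates.} By \eqref{boot}, $|\pa_jb^k|\le C_{K,A}\pi_{kj}/\sqrt{T-t}$. Let $\Pi_{t,s}$ be the transition operator of $\mathcal A+\sum_kb^k\cdot\pa_k$. Let $\Pi^i_{t,s}$ be the same operator with $b^i$ replaced by $0$. The flow of the first diffusion is $C_{K,A}$-Lipschitz for both the Euclidean and the maximum norm. In the second diffusion, moving $x_i$ by $h$ moves particle $i$ by exactly $h$, and each other particle by at most $C_{K,A}|h|/N$. For large $N$ the Euclidean displacement is thus at most $2|h|$.

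If $\mathcal J$ is the derivative of the flow, the Bismut-Elworthy-Li formula \cite{EL} reads
\[
\nabla\Pi_{t,s}\varphi\cdot h=\frac1{s-t}\E\Big[\varphi(\vec X_s)\int_t^s\mathcal J_rh\cdot d(B^1,\dots,B^N)_r\Big].
\]
Applied to both diffusions, after mollifying the drifts, it gives
\begin{equation}\label{BEL}
|\nabla\Pi_{t,s}\varphi|\le\frac{C_{K,A}\|\varphi\|_\infty}{\sqrt{s-t}},\qquad|\pa_i\Pi^i_{t,s}\varphi|\le\frac{2\|\varphi\|_\infty}{\sqrt{s-t}}.
\end{equation}

Differentiating \eqref{Nash}, we get
\begin{equation}\label{diff}
\Big(\pa_t+\mathcal A+\sum_kb^k\cdot\pa_k\Big)\pa_jv^i+S_{ij}=0,
\end{equation}
where
\[
S_{ij}:=\pa_jf^i+\mathbf 1_{\{i=j\}}\pa_xH(x_i,\pa_iv^i)+\sum_{k\ne i}(\pa_jb^k)^\top\pa_kv^i.
\]
For $t<T$, $\pa_jv^i$ lies in $W^{1,2}_{p,\rm loc}$ for all finite $p$. By the It\^o-Krylov formula it has a Duhamel representation on $[t,T']$, $T'<T$, through $\Pi$ with source $S_{ij}$. It has another through $\Pi^i$ with source $S'_{ij}:=S_{ij}+(b^i\cdot\pa_i)\pa_jv^i$. In the resulting estimates we let $T'\uparrow T$ and use \eqref{terminal}.

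For $j=i$, the sum in $S_{ii}$ is at most $C_{K,A}/(N\sqrt{T-t})\le1/\sqrt{T-t}$. The first representation and Gronwall's inequality give $|\pa_iv^i|\le C$. Hence $|b^k|\le C$ and $|\pa_jb^k|\le C(\mathbf 1_{\{j=k\}}+|\pa_j\pa_kv^k|)$. The second representation, \eqref{BEL} and \eqref{Gr} then bound $\sqrt{T-t}\,|\pa_i\pa_iv^i|$ by $C$. Thus
\begin{equation}\label{diag}
|\pa_iv^i|+\sqrt{T-t}\,|\pa_ib^i|\le C.
\end{equation}

For $j\ne i$, let $q(t):=N\max_{j\ne i}\big(\|\pa_jv^i(t)\|_\infty+\sqrt{T-t}\,\|\pa_i\pa_jv^i(t)\|_\infty\big)$, the maximum being over all such pairs. In $S_{ij}$, use \eqref{diag} for the term $k=j$, and $\sum_k|\pa_kv^i|\le K$ for the others. This gives $|S'_{ij}|\le C_K(1+q)/(N\sqrt{T-t})$. By the second representation,
\[
q(t)\le C+C_K\int_t^Tk(t,s)(1+q(s))ds,
\]
so $q\le C_K$ by \eqref{Gr}. We have shown that $\sqrt{T-t}\,|\pa_i\pa_jv^i|\le C_K\pi_{ij}$, with $C_K$ independent of $A$. We fix $A=A(K)$ so that the second bound in \eqref{boot} holds with $A/2$.

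Now $|S_{ij}|\le C_K\pi_{ij}/\sqrt{T-t}$. The first representation and \eqref{BEL} yield
\begin{equation}\label{rough}
\sum_j|\pa_jv^i|\le4L_0+C_K\sqrt{T-t},\qquad|\nabla\pa_jv^i|\le\frac{C_K\pi_{ij}}{\sqrt{T-t}}.
\end{equation}

\medskip
{\it Step 2. Monotonicity at the scale $\delta:=N^{-3/4}$.} We claim that there is $K_0$, independent of $K$, such that for $t_0\in[t_*,T)$,
\begin{equation}\label{meso}
|v^i(t_0,\vec x)-v^i(t_0,\vec x')|\le K_0\delta\qquad\text{whenever}\quad\max_j|x_j-x'_j|\le\delta.
\end{equation}
Let $\vec X,\vec X'$ be the equilibrium states from $\vec x,\vec x'$, driven by the same noises, and let $m,m'$ be their empirical measures. Then $|X^j-X'^j|\le C_K\delta$ for all $j$. Let $\vec X^{[i]}$ be $\vec X$ with $X^i$ replaced by $X'^i$. Put
\begin{gather*}
\varphi^i(y):=v^i(t_0,y,\vec x_{-i})-v^i(t_0,y,\vec x'_{-i}),\qquad D:=\sup_t\avg_j\E|X^j_t-X'^j_t|,\\
I:=\avg_i\E\int_{t_0}^T|b^i(t,\vec X'_t)-b^i(t,\vec X^{[i]}_t)|^2dt.
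\end{gather*}
If $\vec y$ and $\vec y'$ differ only in the $i$-th coordinate, Step 1 gives
\begin{equation}\label{small}
\sum_{k\ne i}|b^k(t,\vec y)-b^k(t,\vec y')|\,|\pa_kv^i(t,\vec y')|+\cW_1(m_{\vec y},m_{\vec y'})\le\frac{C_K|y_i-y'_i|}{N\sqrt{T-t}}.
\end{equation}

Apply It\^o's formula to $v^i(t,y+\beta B^0_t,\vec X^{-i}_t)$. In the filtration of all the noises, this field satisfies \eqref{mild} with $\rho$ replaced by $m$, up to errors in $\tilde g$ and $\tilde f_t$. By \eqref{small}, these errors are at most
\[
\frac{C|y+\beta B^0_T-X^i_T|}N\qquad\text{and}\qquad\frac{C_K|y+\beta B^0_t-X^i_t|}{N\sqrt{T-t}}.
\]
The same holds for $\vec X'$. Apply Lemma \ref{smooth} to the difference of the two fields, with $l=1$ and $y_0=x_i$. By \eqref{diag}, the constant $R$ there does not depend on $K$. We obtain
\begin{equation}\label{phi}
|\varphi^i(y)|+\sqrt{T-t_0}\,|\nabla\varphi^i(y)|\le CD+C_K/N\qquad\text{for }|y-x_i|\le1.
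\end{equation}

Next apply It\^o's formula to $v^i(t,\vec X^{[i]}_t)-v^i(t,\vec X'_t)$. By \eqref{small}, up to an error of at most $C_K\delta/N$,
\begin{align*}
\varphi^i(x'_i)=\E\Big[&G(X'^i_T,m_T)-G(X'^i_T,m'_T)+\int_{t_0}^T\big(F(X'^i_t,m_t)-F(X'^i_t,m'_t)\big)dt\\
&+\int_{t_0}^T\Gamma\big(X'^i_t,\pa_iv^i(t,\vec X^{[i]}_t),b^i(t,\vec X'_t)\big)dt\Big].
\end{align*}
Exchanging $\vec x$ and $\vec x'$ gives the same formula for $-\varphi^i(x_i)$. Add the two and average over $i$. The terms with $F$ and $G$ have a nonnegative sum by \eqref{mon}. So \eqref{coercive} and \eqref{phi} give
\[
cI\le\avg_i[\varphi^i(x'_i)-\varphi^i(x_i)]+\frac{C_K\delta}N\le\frac{\delta\,(CD+C_K/N)}{\sqrt{T-t_0}}.
\]
By \eqref{diag}, $|b^i(t,\vec X_t)-b^i(t,\vec X^{[i]}_t)|\le C|X^i_t-X'^i_t|/\sqrt{T-t}$. Gronwall's inequality therefore gives
\[
D^2\le C\delta^2+C(T-t_0)I\le C\delta^2+C\delta D+C_K\delta/N.
\]
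For large $N$ we have $C_K/N\le\delta$, and so $D\le C\delta$. Now \eqref{meso} follows from \eqref{phi} and \eqref{diag}.

\medskip
{\it Step 3. From the scale $\delta$ to the gradient.} Let $\max_j|h_j|\le1$, so that $|\vec h|\le\sqrt N$. By \eqref{rough}, $|\nabla^2v^i[\vec h,\vec h]|\le C_K\sqrt N/\sqrt{T-t}$. Apply Taylor's formula and \eqref{meso} at $\vec x'=\vec x+\delta\vec h$, and take the supremum over $\vec h$. This gives
\[
\sum_j|\pa_jv^i|\le K_0+\frac{C_KN^{-1/4}}{\sqrt{T-t}}.
\]
Use this bound when $T-t\ge N^{-1/4}$, and \eqref{rough} otherwise. In both cases $\sum_j|\pa_jv^i|\le K_0+4L_0+C_KN^{-1/8}$. With $K:=2(K_0+4L_0+1)$ and $N$ large, this is at most $K/2$, as required.

\medskip
{\it Step 4. The leave-one-out game.} Let $\check v$ solve the truncated leave-one-out system, with feedbacks $\check b^k$, and assume \eqref{boot} for it. Steps 1 and 3 are unchanged, so we only need \eqref{meso}. Let $v$ be the solution just constructed, and $\chi^i:=\check v^i-v^i$. The data of the two systems differ by at most $L_0/N$. Using $\sum_k|\pa_kv^i|\le C$, we find
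\[
\Big|\Big(\pa_t+\mathcal A+\sum_{k\ne i}\check b^k\cdot\pa_k\Big)\chi^i\Big|\le C\max_k|\pa_k\chi^k|+\frac{L_0}N,\qquad|\chi^i(T)|\le\frac{L_0}N.
\]
The second bound in \eqref{BEL} and \eqref{Gr} give $\sqrt{T-t}\,\max_k|\pa_k\chi^k|\le C/N$, and then $|\chi^i|\le C/N$. Hence $\check v$ inherits \eqref{meso} from $v$, with a constant independent of $K$.
\end{proof}

\begin{rem}
Three points are left open.

(i) The constant in Theorem \ref{thm-rate} depends on the bound $R$ for the controls. We have no such bound when $\pa_pH$ is unbounded and the data are not Lipschitz.

(ii) For unbounded $\pa_pH$ in the leave-one-out game, we do not know whether the extra condition in total variation is needed. On the torus it follows from Lipschitz continuity under $\cW_1$.

(iii) Example \ref{eg1} shows that $\eta_N$ is optimal whenever $\omega(r)^2\le C\omega(r^2)$ for small $r$, in particular for all H\"older moduli. For other moduli we only show that the term $\omega(1/N)$ is necessary.
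\end{rem}

\section{Appendix}

\subsection{Some results in Section \ref{s3}}
\begin{proof}[Proof of Proposition \ref{best}]
In case (b) the driver is Lipschitz in $z$, so the backward SDE is wellposed.

In case (a), first replace $H$ by $H_R$. Then $H_R$ is Lipschitz in $(x,z)$, and $H_R(x,z)-H(x,0)$ is bounded. The gradient of \eqref{mild} is the fixed point equation
\[
p_t=\E_{\cF^0_t}\Big[\nabla P_{T-t}\tilde g+\int_t^T\nabla P_{s-t}\big(\tilde f_s+H_R(\cdot+\beta B^0_s,p_s)\big)ds\Big].
\]
Recall that $|\nabla P_s\varphi|\le\min({\rm Lip}\,\varphi,\|\varphi\|_\infty/\sqrt s)$ and ${\rm Lip}(\nabla P_s\varphi)\le{\rm Lip}\,\varphi/\sqrt s$. Also $\sup_t\int_t^Te^{-\lambda(s-t)}k(t,s)ds\to0$ as $\lambda\to\infty$. For large $\lambda$, the right side is therefore a contraction on bounded progressively measurable fields, for the norm $\sup_te^{\lambda t}\|p_t\|_\infty$. For large $A$ and $\lambda$ it preserves the closed condition ${\rm Lip}\,p_t\le Ae^{\lambda(T-t)}/\sqrt{T-t}$. This gives a unique solution $u$ of the truncated equation, with the stated Lipschitz bound on $\pa_xu$.

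Apply the identity
\[
\varphi(\xi+W_s)=P_{s-t}\varphi(\xi+W_t)+\int_t^s\nabla P_{s-r}\varphi(\xi+W_r)\cdot dW_r
\]
to each term of \eqref{mild}, conditionally on $\cF^0_T$, and project on $(\cF_r)$. It follows that $Y_t=u(t,X_t)$ and $Z_t=\pa_xu(t,X_t)$ solve the truncated backward SDE.

Let $\ell(t)$ be the essential supremum of $|\pa_xu(t,\cdot)|$. Compare the backward SDEs started from two points at time $t$, and remove the term in $Z-Z'$ by Girsanov's theorem. Since $|\pa_xH_R|\le L_0(1+|z|)$, we get $\ell(t)\le L_0+L_0\int_t^T(2+\ell(s))ds$. So $\ell\le C$ independently of $R$, and for large $R$ the truncation is inactive. This proves (ii) and the existence statement in (i).

Finally, \eqref{regret} follows by taking the $\PP^\alpha$-expectation in the backward SDE. The uniqueness of the maximizer follows from \eqref{coercive}.
\end{proof}

\subsection{Some results in Section \ref{s5}}
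In both examples $d=T=1$, $\beta=0$, $F=0$, $\xi_i=0$ and $\phi:=\tanh$. We write $S:=\la\phi,m_1\ra$. In the first example the data depend on $N$, but the constants in our assumptions do not.

\begin{eg}\label{eg1}
Let $L(a)=a^2/2$ for $|a|\le1$ and $L(a)=\infty$ otherwise, so that (b) holds. There is an absolute constant $L_0$ with the following property. For every $\omega$ and all large $N$, there is $G$ satisfying Assumption \ref{A1} and \eqref{omega} for which the $N$-player game has an exact equilibrium, and every exact equilibrium satisfies $e\ge\omega(1/N)$.
\end{eg}
\begin{proof}
Let $\vartheta:=A\sqrt{\omega(1/N)}$, where $A$ is an absolute constant chosen below. Take $N$ so large that $\vartheta\le1$. Put $\psi(s):=\min(s_+,\vartheta)$, $h(a):=\int_0^a\min(Ns,1)ds$, and
\[
\ell(\mu):=\la\phi,\mu\ra+\vartheta\sum_yh(\mu\{y\}),\qquad G(x,\mu):=-\psi(\ell(\mu))\big[\phi(x)+\vartheta h'(\mu\{x\})\big].
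\]
The function $\ell$ is convex, and the last bracket is a subgradient of it. As $\psi$ is nonnegative and nondecreasing, $-G(\mu)$ is a subgradient of $\mu\mapsto\int_0^{\ell(\mu)}\psi$. So \eqref{mon} holds. Also $|G|\le2$ and, with $r:={\rm TV}(\mu,\nu)$,
\[
|G(x,\mu)-G(x,\nu)|\le8r+\vartheta^2\min(Nr,1)\le(8+A^2)\,\omega(r).
\]
Since $G(\cdot,\mathcal N(0,1))=0$, the MFE is $\alpha^*=0$.

Under any profile the $X^i_1$ are a.s.\ distinct. The terminal reward of player $i$ is then $-\psi_N[\phi(X^i_1)+\vartheta]$, where $\psi_N:=\psi(S+\vartheta/2)$. This is also the reward of a game with Lipschitz data, so Proposition \ref{fixedN} provides an equilibrium.

Let $\alpha$ be any equilibrium, and put $\lambda:=N^{-1/2}+\sqrt e$. Comparing $X^i$ with $B^i$ gives $\|S\|_{L^2}\le\lambda$, so $\E\psi_N\ge\vartheta/2-\lambda$. Let $\zeta^i$ be the terminal density of the deviation of player $i$ to the constant control $-s$, where $0<s\le1$. As in \eqref{product}, the variables $\zeta^i[\phi(X^i_1)+\vartheta]$ are uncorrelated. They have bounded variances, and means at most $\vartheta-cs$ for an absolute constant $c\in(0,1)$. The average gain from these deviations is nonpositive, so
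\[
0\ge-\frac{s^2}2-\E\Big[\psi_N\Big(\avg_i\zeta^i[\phi(X^i_1)+\vartheta]-S-\vartheta\Big)\Big]\ge-\frac{s^2}2+cs\Big(\frac\vartheta2-\lambda\Big)-C\vartheta\lambda.
\]
With $s=c\vartheta/2$ we get $\lambda\ge c'\vartheta$ for an absolute constant $c'$. Take $A=2/c'$. Since $\omega(1/N)\ge1/N$, we obtain $\sqrt e\ge\sqrt{\omega(1/N)}$.
\end{proof}

The second example shows that the rate in Theorem \ref{thm-Nash} is attained by fixed smooth data.

\begin{eg}\label{eg2}
Let $H(z)=z^2/2$ and $G(x,\mu)=-\phi(x)\la\phi,\mu\ra$. For large $N$, the equilibrium of Theorem \ref{thm-Nash} satisfies $e\ge c/N$.
\end{eg}
\begin{proof}
Again $\alpha^*=0$. In \eqref{diff} we have $|S_{ii}|\le C/(N\sqrt{1-t})$, so
\[
\alpha^i_t=\pa_iv^i(t,\vec X_t)=-\E[\phi'(X^i_1)S\,|\,\cF_t]+O(1/N).
\]
Put $\Sigma:=\avg_jB^j_{1/2}$, $S^0:=\avg_j\phi(B^j_1)$ and $c_1:=\E\phi'(B^1_1)>0$. Then $\E[S^0\Sigma]=c_1^2/(2N)$. In $L^2$ we have
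\[
S-S^0=O(\sqrt e),\qquad\avg_i\phi'(X^i_1)-c_1=O(N^{-1/2}+\sqrt e),\qquad S^0\Sigma=O(1/N).
\]
Therefore, for $t\ge1/2$,
\[
\E\Big[\Sigma\avg_i\alpha^i_t\Big]=-\frac{c_1^2}{2N}+O\big(\sqrt{e/N}+N^{-3/2}\big).
\]
The integral of the left side over $[1/2,1]$ is $O(\sqrt{e/N})$. Hence $\sqrt{e/N}\ge c/N$ for large $N$.
\end{proof}

\end{document}
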